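# Soliton resolution for the defocusing nonlinear Schrödinger equation on star graphs at large powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing nonlinear Schrödinger equation on a star graph with an attractive $\delta$-type vertex condition, a setting which contains the line with an attractive delta potential. Given any bound on the mass, we prove soliton resolution for all sufficiently large powers: every solution is asymptotic in $H^1$ to the sum of an energy ground state, possibly zero, and a linear wave. No smallness, symmetry, decay or spectral assumption is made, and the energy is arbitrary. The proof classifies nonradiating solutions in the limit of infinite power, by a Carleman estimate and complex analysis, and returns to finite powers through a virial estimate which is uniform in the power.

## 1. Introduction

Let $\mathcal G$ consist of $N\ge1$ half-lines joined at one vertex, and let $a>0$. We study
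$$i\partial_tu=Hu+|u|^{p-1}u,\tag{1.1}$$
where $H=-\partial_x^2$ on each edge, with the $\delta$-type condition
$$\psi\text{ is continuous at the vertex},\qquad \sum_e\psi_e'(0)=-Na\,\psi(0).$$
The only eigenvalue of $H$ is $-a^2$, with eigenfunction $e^{-ax}$. We write $H^1$ for the form domain of $H$, and we use the normalized integral $\int=\frac1N\sum_e\int_0^\infty dx$. The flow preserves the *mass* and the *energy*
$$M(\psi)=\int|\psi|^2,\qquad E(\psi)=\int\Big(|\psi'|^2+\frac2{p+1}|\psi|^{p+1}\Big)-a|\psi(0)|^2 .$$

Durand-Simonnet, Galant and Shakarov [6], continuing [7], developed the stationary theory of (1.1) on general noncompact graphs. For $\delta$-type conditions with a negative eigenvalue and $p\ge5$, they showed that *energy ground states*, the minimizers of $E$ at fixed mass, exist for every mass and form a stable set. On a star graph these are the functions $e^{i\theta}Q_\kappa$, $0<\kappa<a$, given in (2.4) below (see [8] for the line). They generate the standing waves $e^{i\kappa^2t}Q_\kappa$. We set $Q_a=0$.

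Our aim is to show that ground states describe the long-time behavior of arbitrary solutions.

**Definition 1.1.** A solution $u$ of (1.1) *resolves* if there exist $\kappa\in(0,a]$, a real function $\theta$, and $u_+\in H^1$ orthogonal to $e^{-ax}$, such that
$$\lim_{t\to+\infty}\big\|u(t)-e^{i\theta(t)}Q_\kappa-e^{-itH}u_+\big\|_{H^1}=0 .$$

**Theorem 1.2.** *Let $N\ge1$, $a>0$ and $M_0>0$. There exists $p_0=p_0(N,a,M_0)$ such that, for every $p\ge p_0$, every $H^1$ solution of (1.1) with $M(u)\le M_0$ resolves.*

The same holds as $t\to-\infty$ by time reversal. In particular, there are no breathers.

**Corollary 1.3.** *Under the same assumptions, a solution whose forward orbit is precompact in $H^1$ has the form $e^{i(\kappa^2t+\theta)}Q_\kappa$.*

Large powers do not make the nonlinearity negligible. A ground state of fixed mass $M>1/(2a)$ satisfies $\kappa\to1/(2M)<a$ and $\int Q_\kappa^{p-1}\to a-1/(2M)$ as $p\to\infty$. The potential in its linearized operator has integral of order $p$.

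The theorem has two limitations. First, $p_0$ comes from a compactness argument and depends on $M_0$. We expect the conclusion for all $p>5$ and all masses, but do not prove it. Second, we only treat star graphs. Some restriction is needed, since a loop carries compactly supported standing waves which are not ground states.

Let us compare with earlier work.

- On the line with a repulsive delta potential, all solutions scatter when $p>5$ [1].
- In the attractive case, Masaki, Murphy and Segata [12] and Cuccagna and Maeda [4] described small solutions. Small weighted perturbations of larger ground states are treated in [13], under a spectral condition left there as a conjecture.
- Deift and Park [5] used integrability to study even solutions of the focusing cubic equation.
- For large data and regular trapping potentials, Tao [17] constructed a compact attractor for radial solutions in high dimensions.
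- In dimension one, for regular potentials and $p>5$, Soffer and Stewart [16] decomposed solutions into a free wave and a weakly localized part, whose mass may still spread slowly.

Neither [17] nor [16] identifies the nonscattering part with a standing wave, which is the content of Theorem 1.2.

As in the work of Komech and Komech [9] on the Klein–Gordon equation with a point nonlinearity, we study the time spectrum of limit solutions. Our nonlinearity is not concentrated at a point, and the main idea is to show that it becomes so as $p\to\infty$. In this limit the nonlinearity acts as a pressure enforcing $|u|\le1$. A Carleman estimate, whose multiplier generates a Markov semigroup in the time variable, shows that a nonradiating solution has no pressure away from the vertex. Its value at the vertex is then a linear mode or an inner function, and a monodromy argument leaves only pure exponentials.

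Several tools come from elsewhere. We use the interaction Morawetz identity of [2, 14], localized to an exterior region as in [16], and a convexity inequality of the type in [3]. Our estimate near the ground states follows the virial method of [10, 4], with a nonlocal correction suggested by the Darboux transformations used in [11]. The additional difficulty here is to make it uniform in $p$.

Section 2 collects preliminaries and Section 3 introduces nonradiating solutions. Section 4 treats the limit $p\to\infty$, and Section 5 contains the virial estimate. The main results are proved in Section 6.

## 2. Preliminaries

We fix $N$, $a$ and $M_0$, on which all constants may depend, and we put $\sigma=(p-1)/2\ge3$. Constants are independent of $\sigma$ unless stated otherwise.

### 2.1. Properties of solutions

Equation (1.1) is globally well posed in $H^1$, see [7, Proposition 2.4], and each solution is bounded in $H^1$. We write
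$$\rho=|u|^2,\quad j=\operatorname{Im}(\bar uu_x),\quad f=\rho^\sigma,\quad F=\frac{\rho^{\sigma+1}}{\sigma+1},\quad P=\sigma F .$$
On each edge,
$$\rho_t+2j_x=0,\qquad j_t+T_x=0,\qquad T=2|u_x|^2-\tfrac12\rho_{xx}+P.\tag{2.1}$$
If $\varphi$ is bounded with bounded derivatives, is the same on all edges, and $\varphi(0)=0$, then
$$\frac d{dt}\int\varphi j=\int\Big(\varphi'(2|u_x|^2+P)+\tfrac12\varphi''\rho_x\Big)-a\varphi'(0)\rho(t,0).\tag{2.2}$$
On a single edge, let $\chi\ge0$ be smooth, zero near the vertex and constant near infinity, and let $n=\int_0^x\chi\rho$. Then (2.1) gives
$$\frac d{dt}\int\chi nj=\int\chi^2(\rho_x^2+\rho P)+\int\chi\chi'\rho\rho_x+\int\chi'nT+2\int\chi j\int_0^x\chi'j.\tag{2.3}$$
These identities extend to $H^1$ solutions by the usual approximation.

Let $t_n\to+\infty$. By the Arzelà–Ascoli theorem and uniqueness, a subsequence of $u(t_n+\cdot)$ converges to a solution $v$, locally uniformly on $\mathbb R\times\mathcal G$ and weakly in $H^1$ at each time. We call $v$ a *limit solution* of $u$.

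### 2.2. Ground states

For $0<\kappa<a$, the function $Q=Q_\kappa$ is given on every edge by
$$Q(x)=\big[(\sigma+1)(a^2-\kappa^2)\big]^{\frac1{2\sigma}}\Big(\cosh\sigma\kappa x+\frac a\kappa\sinh\sigma\kappa x\Big)^{-\frac1\sigma}.\tag{2.4}$$
It decreases with $\kappa$. We write $\lambda=Q(0)$, and $f_Q,F_Q,P_Q$ for the values of $f,F,P$ at $Q$. If $\coth c=a/\kappa$, then
$$\beta:=-\frac{Q'}Q=\kappa\coth(\sigma\kappa x+c),\qquad f_Q=\frac{(\sigma+1)\kappa^2}{\sinh^2(\sigma\kappa x+c)}=-\Big(1+\frac1\sigma\Big)\beta'.\tag{2.5}$$
For $\psi\in H^1$, an integration by parts gives
$$(E+\kappa^2M)(\psi)-(E+\kappa^2M)(Q)=\int Q^2\big|(\psi/Q)'\big|^2+\int\big(F-F_Q-f_Q(|\psi|^2-Q^2)\big).\tag{2.6}$$
The right side is nonnegative and vanishes only if $\psi=e^{i\theta}Q$.

Fix $\kappa_0\in(0,a)$ with $1/(2\kappa_0)>M_0+2$. With $s=(a-\kappa)/(a+\kappa)$, we have
$$Q=\lambda e^{-\kappa x}\Big(\frac{1-s}{1-se^{-2\sigma\kappa x}}\Big)^{1/\sigma}.$$
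Hence, uniformly for $\kappa\in[\kappa_0,a)$ as $\sigma\to\infty$,
$$\lambda\le1+o(1),\qquad Q=\lambda e^{-\kappa x}\big(1+O(\sigma^{-1})\big),\qquad x(\beta-\kappa)=O(\sigma^{-1}),\tag{2.7}$$
$$-\partial_\kappa Q=\Big(\frac{\kappa}{\sigma(a^2-\kappa^2)}+x+O(\sigma^{-1})\Big)Q,\qquad\partial_\kappa\beta=O(1).$$
For large $\sigma$, every ground state of mass at most $M_0+2$ therefore has $\kappa>\kappa_0$. Using $\mu=M(Q)$ or $c=\int e^{-ax}Q$ as the parameter, we obtain
$$|\partial_\mu\kappa|\lesssim\lambda^{-2},\qquad \lambda^2\big(|\partial_\mu Q|+|\partial_\mu Q'|\big)+\lambda\big(|\partial_cQ|+|\partial_cQ'|\big)\lesssim(1+x)Q.\tag{2.8}$$
In particular, $\lambda^2$ is a Lipschitz function of $\mu$, uniformly in $\sigma$.

Finally, let
$$\|\psi\|_w=\sup e^{-\kappa_0x/4}|\psi|,\qquad\mathcal B=\{e^{i\theta}Q_\kappa\mid M(Q_\kappa)\le M_0+1\},\qquad d(\psi)=\inf_{q\in\mathcal B}\|\psi-q\|_w .$$
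Note that $0\in\mathcal B$. On bounded subsets of $H^1$, convergence in $\|\cdot\|_w$ is locally uniform convergence.

## 3. Nonradiating solutions

Fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $[0,1]$, $\zeta=1$ on $[4,\infty)$ and $\zeta'>0$ on $[2,3]$. Put $\zeta_\ell=\zeta(\cdot/\ell)$, and define the exterior momentum $J_\ell=\int\zeta_\ell\,j$.

**Lemma 3.1.** *There exists $C_0$ such that, for every solution with $M(u)\le M_0$, there is $J_\infty\in\mathbb R$ satisfying*
$$\limsup_{t\to\infty}|J_\ell(t)-J_\infty|\le C_0/\ell\qquad\text{for all }\ell\ge1 .$$

*Proof.* We use two facts. By (2.2), $J_\ell(t)+Ct/\ell^3$ is nondecreasing. For $1\le\ell\le L$, the difference $J_\ell-J_L$ is the time derivative of $\frac12\int\rho\int_0^x(\zeta_\ell-\zeta_L)=O(L)$, so its average over an interval of length $L^2$ is $O(1/L)$.

Let $A_\ell$ be the average of $J_\ell$ over $[t,t+\ell^2]$. These facts give $J_\ell(t)\le A_\ell+C/\ell$, and $A_\ell\le A_L+C/\ell$ for $\ell\le L\le2\ell$. Summing a geometric series, and arguing in the same way backward in time, we find for all $L\ge\ell$ that
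$$\frac1{L^2}\int_{t-L^2}^tJ_1-\frac C\ell\le J_\ell(t)\le\frac1{L^2}\int_t^{t+L^2}J_1+\frac C\ell .$$
Set $J_\infty=\liminf_{t\to\infty}t^{-1}\int_0^tJ_1$. It remains to take $L=\sqrt t$ on the left and $L\to\infty$ on the right. ∎

**Definition 3.2.** A solution $v$ with $M(v)\le M_0$ is *nonradiating* if $J_\ell(t)-J_\ell(s)\le2C_0/\ell$ for all real $s<t$ and all $\ell\ge1$.

This class is invariant under time translations and under $v(t)\mapsto\bar v(-t)$. By (2.2), its elements satisfy
$$\int_t^{t+\ell^2}\!\!\int_{2\ell}^{3\ell}\big(|v_x|^2+P\big)\le C\qquad(t\in\mathbb R,\ \ell\ge1).\tag{3.1}$$

**Lemma 3.3.** *Let $M(u)\le M_0$. All limit solutions of $u$ are nonradiating, and at least one has nonpositive energy.*

*Proof.* By (2.2), $J_\ell(t)-J_\ell(s)$ is lower semicontinuous under the convergence defining limit solutions. The first claim thus follows from Lemma 3.1.

For the second, apply (2.2) with $\varphi'=1-\zeta_L$ and average in time. This gives $t_L\ge L$ at which
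$$\int_0^L(2|u_x|^2+P)-a\rho(t_L,0)\le C/L .$$
Since $P\ge F$, any weak limit of $u(t_L)$ has nonpositive energy. ∎

**Lemma 3.4.** *For every $K$ there exists $X$, independent of $\sigma$, such that nonradiating solutions with $\sup_t\|v(t)\|_{H^1}\le K$ satisfy $|v(t,x)|\le\frac12$ for $x\ge X$.*

*Proof.* Apply (2.3) with $\chi=\chi_0(\cdot/\ell)$, where $\chi_0\in C_c^\infty(2,3)$ and $\chi_0(5/2)=1$. Let $k(t)=\int_{2\ell}^{3\ell}(|v_x|^2+P)$. Since $\int_{2\ell}^{3\ell}(|\rho_x|+\rho^2)\lesssim\sqrt k+\ell^{-1}$, we obtain
$$\frac d{dt}\int\chi nj\ge\frac12\int\big((\chi\rho)_x\big)^2-C\Big(\frac k\ell+\frac1{\ell^3}\Big),\qquad\Big|\int\chi nj\Big|\lesssim\sqrt k .$$
Fix $t_0$. By (3.1), there are times $t_\pm\in t_0\pm[1,1+\ell^2]$ with $k(t_\pm)\lesssim\ell^{-2}$. Integrating between them and using $\|h\|_\infty^3\lesssim\|h\|_1\|h'\|_2^2$, we get
$$\int_{t_0-1}^{t_0+1}\rho(t,5\ell/2)^3\,dt\lesssim\ell^{-1}.$$
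Now $\rho$ is bounded in $H^1$ and $\rho_t$ in $H^{-1}$, in terms of $K$ only. So $\rho$ is uniformly Hölder continuous in time, and the claim follows. ∎

## 4. The large power limit

This section is devoted to the following result.

**Proposition 4.1.** *For every $\varepsilon>0$ there exists $\sigma_1$ such that, if $\sigma\ge\sigma_1$, every nonradiating solution with $E(v)\le0$ satisfies $d(v(t))\le\varepsilon$ for all $t$.*

### 4.1. Compactness

Let $\sigma_n\to\infty$, and let $v_n$ be corresponding nonradiating solutions with $E(v_n)\le0$. Since $|\psi(0)|^2\le2\|\psi\|_2\|\psi'\|_2$, there is $K_0$ such that
$$\|v_n(t)\|_{H^1}\le K_0,\qquad\int F_n\le K_0.\tag{4.1}$$
By (2.2),
$$\sup_{n,t}\int_t^{t+1}\!\!\int_0^LP_n<\infty\qquad\text{for every }L.\tag{4.2}$$
Hence $f_n$ and $f_nv_n$ are bounded in $L^1_{\rm loc}$, and $\partial_tv_n$ is bounded in $L^1_{\rm loc}(\mathbb R;H^{-1}_{\rm loc})$. By the Aubin–Lions–Simon lemma [15, Corollary 4], a subsequence converges in $L^2_{\rm loc}(\mathbb R;C_{\rm loc}(\mathcal G))$ to some $u\in L^\infty(\mathbb R;H^1)$ of mass at most $M_0$.

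The $\rho_n$ are equicontinuous, so $\rho_n\to|u|^2$ locally uniformly, and (4.1) forces $|u|\le1$. We put $g(t)=u(t,0)$.

Let $\Omega=-i\partial_t$. The *spectrum* of a function of $t$ is the support of its Fourier transform. The operator $S_x=e^{-x|\Omega|^{1/2}}$, $x>0$, is convolution with a strictly positive probability density. Two multipliers with integrable kernels whose symbols agree on $[0,\infty)$ agree on bounded functions with spectrum in $[0,\infty)$.

Let $X$ be given by Lemma 3.4 for $K=K_0$.

**Lemma 4.2.** *On each edge, for $x>y>X$, the spectrum of $u(\cdot,y)$ lies in $[0,\infty)$ and $u(\cdot,x)=S_{x-y}u(\cdot,y)$. Moreover, $\partial_xv_n\to u_x$ in $L^2_{\rm loc}(\{x>X\})$.*

*Proof.* For $x>X$ we have $f_n\to0$ uniformly, so $u_{xx}=\Omega u$. The bound on $u_x$ in (3.1) passes to the limit.

Let $h=\alpha(\Omega)u$ with $\alpha\in C_c^\infty(-\infty,0)$, and let $k=\sqrt{-\Omega}$. Then
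$$h(x)=\cos(k(y-x))h(y)-k^{-1}\sin(k(y-x))h_y(y).$$
Average in $y$ against $\omega=\ell^{-1}\omega_0(\cdot/\ell)$, where $\omega_0\in C_c^\infty(2,3)$ has integral one. This gives
$$h(x)=-\int k^{-1}\sin(k(y-x))\,\alpha(\Omega)\,(2\omega u_y+\omega'u)\,dy .$$
The time kernel of this multiplier is bounded in $L^2$, and is $O(t^{-2})$ for $|t|\ge C\ell$ by nonstationary phase. By (3.1), $|h(t,x)|\lesssim\ell^{-1/2}$. Thus $h=0$.

If instead $\alpha\in C_c^\infty(0,\infty)$, the bounded function $h_x+\sqrt\Omega h$ equals $S_{y-x}$ applied to its value at any $y>x$. Letting $y\to\infty$ shows that it vanishes. So $u(\cdot,x)-S_{x-y}u(\cdot,y)$ has spectrum in $\{0\}$ and is independent of $t$. Averaging the equation in time shows that it is affine in $x$. Being bounded and zero at $x=y$, it vanishes.

In particular, $u$ is smooth for $x>X$ and satisfies (2.1) there with $P=0$. Let $\mathfrak m\ge0$ be a weak limit of $|\partial_xv_n|^2-|u_x|^2$. Passing to the limit in (2.1) gives $\partial_x\mathfrak m=0$ for $x>X$. By (4.1), $\mathfrak m$ is finite on every strip of finite duration, so $\mathfrak m=0$ there. ∎

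### 4.2. A Carleman estimate

The functions above do not decay in time, so we use a weight. For $0<\gamma\le1$, let $\chi(t)=(1+\gamma^2t^2)^{-3/8}$ and $\mathcal H=L^2(\chi^2dt)$.

**Lemma 4.3.** *Let $\alpha(\xi)=c_0+c_1\xi+\hat k(\xi)$ be real, with $|c_1|\le A$ and $|k(t)|\le A(1+|t|)^{-3/2}$. Then*
$$\|\chi\alpha(\Omega)\chi^{-1}-\alpha(\Omega)\|_{L^2\to L^2}\le\epsilon:=CA\gamma^{1/2}.$$
*Consequently, on $\mathcal H$,*
$$\|\alpha(\Omega)^*-\alpha(\Omega)\|\le2\epsilon,\qquad\operatorname{Re}\alpha(\Omega)\ge\inf\alpha-\epsilon,\qquad\|\alpha(\Omega)\|\le\sup|\alpha|+\epsilon .$$

*Proof.* The linear term contributes $O(A\gamma)$. For the rest, by scaling it suffices to show that, when $\gamma=1$, the kernel $|t-s|^{-3/2}|\chi(t)/\chi(s)-1|$ defines a bounded operator. Where $|s|\le2|t|+2$, it is at most $C\min(|t-s|^{-1/2},|t-s|^{-3/2})$. Elsewhere it is at most $C\chi(t)\chi(s)$, which is square integrable. ∎

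**Proposition 4.4.** *The spectrum of $g$ lies in $[0,\infty)$, and $u(\cdot,x)=S_xg$ for all $x>0$ on every edge.*

*Proof.* Fix an edge and $x_1\in(0,X/2)$, and let $\tau$ be large. Constants below are independent of $\tau$. We identify symbols with the corresponding functions of $\Omega$. Let
$$m=(\tau-|\xi|^{1/2})_+,\qquad\Lambda=\tau-m,\qquad b=\Lambda^2-\xi .$$
Then $b=0$ on $[0,\tau^2]$ and $mb\ge0$.

Write $b=b_0+b_1$, where $b_0$ is $b$ times a smooth cutoff equal to $1$ on $[-2,0]$ and supported in $[-3,1]$. Let $\eta$ be a smooth cutoff equal to $0$ on $[-1,\tau^2-2]$ and to $1$ outside $(-2,\tau^2-1)$. Both cutoffs take values in $[0,1]$. Thus $|b_0|\le6$, $b_1\eta=b_1$ and $mb_1\ge0$.

All symbols to which we apply Lemma 4.3 have $A\le\tau^C$, since their only singularities are corners and a square root. We take for $\gamma$ a negative power of $\tau$ such that $\epsilon\le\tau^{-10}$. Norms and real scalar products are those of $\mathcal H$.

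*Step 1: A differential inequality.* Dropping the index $n$, set
$$U=e^{\tau x}v,\qquad W=U_x-mU=e^{\tau x}(v_x+\Lambda v),\qquad V=\eta U,\qquad Y=b_0U .$$
The equation $v_{xx}-\Omega v=fv$ becomes
$$e^{\tau x}fv=W_x-(\tau+\Lambda)W+Y+b_1V .$$
We take the scalar product with $2W$. In the last term we write $W=V_x-mV+(1-\eta)W$. Lemma 4.3, together with $mb_1\ge0$ and $b_1(1-\eta)=0$, gives
$$2\langle b_1V,W\rangle\le\partial_x\langle b_1V,V\rangle+C\epsilon\|V\|\big(\|W\|+\tau\|V\|\big).$$
Therefore $\mathcal E=\|W\|^2+\langle b_1V,V\rangle$ satisfies
$$\partial_x\mathcal E\ge2\langle e^{\tau x}fv,W\rangle+\tau\|W\|^2-\|Y\|^2-\|V\|^2.\tag{4.3}$$
Moreover, $\langle b_1V,V\rangle=-\langle\Omega U,U\rangle+\langle\mathcal TU,U\rangle$ for a fixed operator $\mathcal T$ of norm $O(\tau^2)$. By the equation,
$$-\langle\Omega U,U\rangle=e^{2\tau x}\int_{\mathbb R}\chi^2\big(|v_x|^2+f\rho-\tfrac12\rho_{xx}\big)\,dt.\tag{4.4}$$
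For $H^1$ solutions, one first convolves the equation in time with a mollifier and then removes it using (4.4). This proves (4.3) in the sense of distributions in $x$.

*Step 2: The nonlinear term.* The function $m$ is even, and is convex and nonincreasing on $(0,\infty)$. By Pólya's criterion its kernel $\check m$ is nonnegative, with integral $\tau$. Hence
$$\Lambda v(t)=\int\check m(s)\big(v(t)-v(t-s)\big)\,ds .$$
Since $F$ is a convex function of $v$ with gradient $2fv$, we have pointwise
$$2f\operatorname{Re}\big(\bar v(v_x+\Lambda v)\big)\ge(\partial_x+\Lambda)F .$$
By (4.2), $F_n=P_n/\sigma_n$ tends to zero in $L^1_{\rm loc}$, uniformly under time translations. As $\chi^2$ is integrable, the first term on the right of (4.3) is bounded below by a sequence tending to zero in distributions.

Along a subsequence, $\mathcal E_n\to\mathcal E_\infty$ in distributions. From now on, $U,W,V,Y$ refer to the limit $u$. The functions $U_n,V_n,Y_n$ converge strongly and $W_n$ converges weakly, so
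$$\partial_x\mathcal E_\infty\ge\tau\|W\|^2-\|Y\|^2-\|V\|^2.\tag{4.5}$$
In particular, $\mathcal E_\infty$ is locally of bounded variation.

*Step 3: The endpoints.* Test (4.4) against a fixed nonnegative bump function in $(0,x_1)$. We find a continuity point $x_0\in(0,x_1)$ of $\mathcal E_\infty$ such that
$$\mathcal E_\infty(x_0)\ge-\tau^Ce^{2\tau x_1},\qquad\|U(x_0)\|^2\le\tau^Ce^{2\tau x_1}.$$
For $x>X$, Lemma 4.2 shows that $\mathcal E_\infty$ is the quantity $\mathcal E$ computed on $u$. Let $s=(|\xi|^{1/2}-\tau)_+$ and $k=\min(e,e^{\tau-|\xi|^{1/2}})$. By the same lemma, at $x=X+2$,
$$V=kV(X+1),\qquad W=-sV,\qquad b_1V=-(|\xi|-\tau^2)_+V .$$
Since $s^2-(|\xi|-\tau^2)_+=-2\tau s\le0$, Lemma 4.3 yields $\mathcal E_\infty(X+2)\le\|V(X+1)\|^2$.

*Step 4: Conclusion.* Let $Z=\int_{x_0}^{X+2}\|W\|^2dx$. For any of our multipliers $\alpha$, we have $(\alpha U)_x=m\alpha U+\alpha W$. Split $\eta=\eta_1+\eta_2$, with $\eta_1$ compactly supported in $(-\infty,0)$ and $\eta_2$ supported in $\{|\xi|\ge\tau^2-2\}$.

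The functions $b_0U$ and $\eta_1U$ vanish at $X+2$. We integrate their equations backward, using $m\ge0$. For $\eta_2U$ we may replace $m$ by $\min(m,1)$, and we integrate forward from $x_0$. Gronwall's lemma gives
$$\sup_{[x_0,X+2]}\big(\|Y\|^2+\|V\|^2\big)\le C\big(Z+\|U(x_0)\|^2\big).$$
Integrating (4.5), we obtain $(\tau-C)Z\le\tau^Ce^{2\tau x_1}$. Hence
$$\int_{2x_1}^{X+2}\|u_x+\Lambda u\|^2dx\le\tau^Ce^{-2\tau x_1}\longrightarrow0\qquad(\tau\to\infty).$$
By Duhamel's formula, $u(\cdot,x)-e^{-(x-y)\Lambda}u(\cdot,y)\to0$ in $L^2_{\rm loc}(\mathbb R)$ for $2x_1\le y<x\le X+2$. The kernels of $e^{-(x-y)\Lambda}$ are probability measures converging narrowly to that of $S_{x-y}$. Thus $u(\cdot,x)=S_{x-y}u(\cdot,y)$.

Since $x_1$ is arbitrary, we may let $y\to0$, and Lemma 4.2 extends the formula to all $x$. The symbol of $S_x$ is smooth and nonzero on $(-\infty,0)$, so the claim on the spectrum also follows from Lemma 4.2. ∎

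### 4.3. The equation at the vertex

*Proof of Proposition 4.1.* Since $u$ has finite mass, $g$ is not a unimodular constant. Hence $|S_xg|<1$ for $x>0$, and $f_n\to0$ locally uniformly there. It follows that $v_n\to u$ locally uniformly for $x>0$, and then up to the vertex by (4.1). In particular, $g$ is continuous.

Along a subsequence, $f_n$ converges to a measure $\nu(dt)\ge0$ at the vertex, supported in $\{|g|=1\}$. The weak form of (1.1) gives in the limit
$$|\Omega|^{1/2}g=(a-\nu)g.\tag{4.6}$$

*Case 1: $|g|<1$ on an interval.* By (4.6), the tempered distribution $\nu g$ has spectrum in $[0,\infty)$. It is therefore the boundary value of a function holomorphic in the upper half-plane. As it vanishes on an interval, it is zero. Then (4.6) shows that $g$ is a multiple of $e^{ia^2t}$.

*Case 2: $|g|\equiv1$.* The function $g$ extends to a bounded holomorphic function in the upper half-plane. By Schwarz reflection, it extends to a meromorphic function on $\mathbb C$ with no real poles. The left side of (4.6) is the restriction to $\mathbb R$ of
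$$h(z)=\frac1{2\sqrt\pi}\int_0^\infty\big(g(z)-g(z+is)\big)s^{-3/2}\,ds .$$
This function is holomorphic on the connected set obtained by removing from $\mathbb C$ the downward vertical rays starting at the poles of $g$. By (4.6), $h/g$ is real on $\mathbb R$. By reflection, $h/g$ extends meromorphically to $\mathbb C$, and so does $h$.

Suppose that $g$ has a pole. Choose one, $z_0$, with no pole vertically above it. The integral above maps $(z-z_0)^{-k}$ to a nonzero multiple of $(z-z_0)^{-k-1/2}$. It maps $g$ minus its principal part to a function holomorphic near $z_0$. So $h$ has a branch point at $z_0$, a contradiction.

Thus $g$ is entire and, by reflection, has no zeros. The nonnegative harmonic function $-\log|g|$ on the upper half-plane vanishes on $\mathbb R$, so it equals $\kappa^2\operatorname{Im}z$ for some $\kappa\ge0$. Hence $g=e^{i(\kappa^2t+\theta)}$. Here $\kappa>0$ because the mass is finite, and $\kappa\le a$ by (4.6).

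In both cases $u(0,x)=e^{i\theta}\lambda e^{-\kappa x}$, where either $\kappa=a$ and $\lambda\le1$, or $\kappa\le a$ and $\lambda=1$. Up to its phase, such a profile is determined by its mass. By (2.4) and (2.7), it is the uniform limit, as $\sigma\to\infty$, of ground states of the same mass. Therefore $d(v_n(0))\to0$. Since the sequence was arbitrary and the class is invariant under time translations, the proposition follows. ∎

## 5. A virial estimate uniform in the power

For a small $\delta>0$, let
$$\varphi(x)=\frac x{1+\delta x},\qquad D(r)=\int\Big|\Big(\frac r{1+\delta x}\Big)_x\Big|^2,\qquad\|r\|_*^2=D(r)+|r(0)|^2 .$$
With constants independent of $\delta$, we have $|r(x)|\lesssim(1+\delta x)(1+\sqrt x)\|r\|_*$ and $\|r_x\|_{L^2(0,4/\delta)}\lesssim\|r\|_*$.

**Proposition 5.1.** *There exist $\delta,\varepsilon_0,\sigma_0,C>0$ with the following property. Let $\sigma\ge\sigma_0$, and let $u$ be a solution with $d(u(t))\le\varepsilon_0$ on an interval. Assume that one of the following holds on the whole interval:*
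$$\text{(I) }\ |u(t,0)|\le\tfrac34,\qquad\qquad\text{(II) }\ |u(t,0)|\ge\tfrac12 .$$
*Then $u=q+r$, where $q(t)=e^{i\theta(t)}Q_{\kappa(t)}$ and $\|r\|_w\le Cd(u)$. There is a bounded function $G(t)\ge\|r(t)\|_*^2$ such that:*

1. *$\mathcal R=-(iq_t+\kappa^2q)$ satisfies $|\mathcal R|+|\mathcal R_x|\le C(\sqrt G+G)e^{-\kappa_0x/2}$;*
2. *there is a function $\tilde\mu$ with $|\tilde\mu-M(q)|\le C\|r\|_w$ and $|\tilde\mu'|\le CG$;*
3. *for $s<t$, $\ \int_s^tG\le C\big(\big[\int\varphi j\big]_s^t+Cd(u(s))+Cd(u(t))\big)$.*

The remainder $r$ is not assumed to be small in $H^1$. In this section, $C$ is independent of $\delta$ unless it is written $C_\delta$. We denote by $o(1)$ a quantity which tends to zero as $\sigma\to\infty$ and $\varepsilon_0\to0$, for fixed $\delta$.

### 5.1. The basic identity

Write $e^{-i\theta}r=r_1+ir_2$ and $\mathcal N=fu-f_Qq$. The remainder satisfies the vertex condition and
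$$ir_t+r_{xx}=\mathcal N+\mathcal R.\tag{5.1}$$
Let $I_1=\int\varphi\operatorname{Im}(\bar rr_x)$. Integration by parts gives
$$\int\big(2\varphi'|r_x|^2+\varphi''\operatorname{Re}(\bar rr_x)\big)=2D+\delta^2\int(\varphi')^2|r|^2-\delta|r(0)|^2 .$$
The computation leading to (2.2) therefore yields
$$I_1'\ge2D-(a+\delta)|r(0)|^2+\int\mathcal P+\operatorname{Re}\int\bar{\mathcal R}\,(2\varphi r_x+\varphi'r),\tag{5.2}$$
where $\Xi=(\varphi'-2\beta\varphi)Q$ and
$$\mathcal P=\varphi'\big(P-P_Q-2\sigma f_QQr_1\big)-\Xi\big(f\,(Q+r_1)-f_QQ-(2\sigma+1)f_Qr_1\big).$$

Let $\mathcal O=\mathcal G$ in case (I) and $\mathcal O=\{x\ge\delta\}$ in case (II). Put $h_0=\max(\frac45,e^{-\kappa_0\delta/2})$ and $h_1=(1+h_0)/2$. By (2.7) and $\sup_{y>0}(2y-1)e^{-y}<\frac12$, we have $Q\le h_0$ and $|\Xi|\le h_0\varphi'$ on $\mathcal O$. Define
$$\Pi=P\,\mathbf 1_{\mathcal O\cap\{|u|\ge h_1\}},\qquad G=\|r\|_*^2+\int\varphi'\Pi .$$
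Then, on $\mathcal O$,
$$|\mathcal N|+|f-f_Q|(1+|r|)\le o(1)|r|+C\Pi,\qquad\mathcal P\ge c_\delta\varphi'\Pi-o(1)e^{-\kappa_0x/2}|r|^2,\tag{5.3}$$
with $c_\delta>0$.

Indeed, where $|u|<h_1$, the derivatives of the nonlinearity are exponentially small in $\sigma$, and the first bracket in $\mathcal P$ is nonnegative by convexity. Where $|u|\ge h_1$, we have $|\Xi|f|u|\le\frac{(\sigma+1)h_0}{\sigma h_1}\varphi'P$. There the terms containing $f_Q$ are exponentially small, and $|r|\ge h_1-h_0$.

We also record that, for $\kappa\in[\kappa_0,a]$,
$$|r(0)|\le\Big(\frac D{2\kappa}\Big)^{1/2}+\kappa\Big|\int e^{-\kappa x}r\Big|+C\delta\|r\|_*.\tag{5.4}$$
This follows by integrating $\int e^{-\kappa x}(r/(1+\delta x))_x$ by parts.

### 5.2. Small amplitude

*Proof of Proposition 5.1 in case (I).* Let $c(t)=\int e^{-ax}u$, and let $q$ be the ground state with $\int e^{-ax}q=c$. By (2.8), $q$ is a uniformly Lipschitz function of $c$, so $\|r\|_w\lesssim d(u)$. We have
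$$c'-i\kappa^2c=-i\int e^{-ax}\mathcal N .$$
By phase covariance, (2.8) and (5.3),
$$|\mathcal R|+|\mathcal R_x|\le\Big(o(1)\|r\|_*+C\int\varphi'\Pi\Big)e^{-\kappa_0x/2}.$$
This proves (1). After an integration by parts, it also shows that the last term of (5.2) is $o(1)G$.

Since $\int e^{-ax}r=0$, (5.2)–(5.4) give $I_1'\ge c_\delta G$ for small $\delta$. As $I_1=\int\varphi j+\int\Xi r_2$, (3) follows.

Finally, let $\tilde\mu=M(u)-M(r)$. By (5.1), $\tilde\mu'=-2\operatorname{Im}\int\bar r\big((f-f_Q)q+\mathcal R\big)$, which gives (2). ∎

### 5.3. Large amplitude

In case (II), $f-f_Q$ has no useful uniform bound near the vertex. We arrange that it appears there only in an expression with a favorable sign.

*Proof of Proposition 5.1 in case (II).*

*Step 1: Modulation.* We choose $\theta$ and $\mu=M(Q)$ so that
$$\int\zeta_\delta Qr_2=0,\qquad2\int Qr_1+\int(1-\zeta_\delta)|r|^2=0.\tag{5.5}$$
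By (2.8), the Jacobian with respect to $(\theta,\mu)$ is $-\operatorname{diag}(\int\zeta_\delta Q^2,1)+O(\|r\|_w)$. The implicit function theorem thus applies uniformly in $\sigma$, and gives $\|r\|_w\lesssim d(u)$. With $\gamma=\theta'-\kappa^2$, we have
$$\mathcal R=e^{i\theta}(\gamma Q-i\mu'\partial_\mu Q).$$

The second expression in (5.5) equals $\int\big(2\zeta_\delta Q(Q+r_1)+(1-\zeta_\delta)\rho-(1+\zeta_\delta)Q^2\big)$. Differentiating both conditions, and using $\rho_t=-2j_x$, we obtain
$$(1+o(1))\mu'=-2\int\zeta_\delta'\operatorname{Im}(\bar rr_x)+2\int\zeta_\delta Q(f-f_Q)r_2,$$
$$\gamma\int\zeta_\delta Q(Q+r_1)=-\int\zeta_\delta'(Q\,\partial_xr_1-Q'r_1)-\int\zeta_\delta Q(f-f_Q)(Q+r_1)+o(1)\mu' .$$
By (5.3),
$$|\mu'|\le C_\delta G,\qquad|\gamma|\le C\delta^{-1/2}\|r\|_*+C_\delta G.\tag{5.6}$$
This proves (1), and (2) with $\tilde\mu=\mu$. Moreover, (5.5) and (2.7) give
$$\Big|\int e^{-\kappa x}r\Big|\le(C\delta+o(1))\|r\|_*.\tag{5.7}$$
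The last term of (5.2) equals $-\gamma\int\Xi r_1+o(1)G$.

We call a term *negligible* if it is bounded by $C\sqrt\delta\,\|r\|_*^2+o(1)G$.

*Step 2: Cancellation of the phase term.* Let $s=\frac1N\sum_er_e$ and $\omega=\zeta_\delta(1-\zeta_{1/\delta})$. Let $w=\omega s$, extended by zero to $\mathbb R$. Define
$$\mathcal Kw(x)=\int_{\mathbb R}\operatorname{sgn}(y-x)e^{-\kappa|x-y|}w(y)\,dy,\qquad I_2=\kappa\operatorname{Im}\int w\,\overline{\mathcal Kw}.$$
The operator $\mathcal K$ is real and antisymmetric, and it commutes with $\partial_x$. It satisfies $\|\mathcal Kw\|_2\lesssim\|w_x\|_2\lesssim\delta^{-1/2}\|r\|_*$. By (5.1),
$$I_2'=-2\kappa\operatorname{Re}\int\big(\omega(\mathcal N+\mathcal R)+2\omega's_x+\omega''s\big)\overline{\mathcal Kw}+\kappa'\partial_\kappa I_2 .$$
The terms containing $\mathcal N$, $\mu'$ or $\kappa'$ are $o(1)G$, by (5.3), (5.6) and (2.8).

The term containing $\gamma$ is $2\kappa\gamma\int\mathcal K(\omega Q)\,\omega r_1$. For $x>0$,
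$$2\kappa\,\mathcal K\big(e^{-\kappa x}\mathbf 1_{x>0}\big)=(1-2\kappa x)e^{-\kappa x}.$$
On the other hand, $\Xi=\lambda(1-2\kappa x)e^{-\kappa x}+O((\delta+\sigma^{-1})e^{-\kappa_0x/2})$ by (2.7). Hence
$$\Big|2\kappa\int\mathcal K(\omega Q)\,\omega r_1-\int\Xi r_1\Big|\le\min\big\{(C\delta+o(1))\|r\|_*,\ o(1)\big\}.$$
By (5.6), the product of this difference with $\gamma$ is negligible.

It remains to treat $2\omega's_x+\omega''s$. On $[1/\delta,4/\delta]$ its $L^2$ norm is $O(\delta\|r\|_*)$, so its contribution is negligible. On $[\delta,4\delta]$ it contributes
$$-2\kappa\operatorname{Re}\int\zeta_\delta'\Big(s_x\overline{\mathcal Kw}-s\,\overline{(\mathcal Kw)_x}\Big).$$
We have $(\mathcal Kw)_x=-2w+\kappa\int e^{-\kappa|x-y|}w(y)\,dy$. By (5.7), both $\mathcal Kw$ and the last integral are bounded by $(C\delta+o(1))\|r\|_*$ on $[0,4\delta]$. Up to negligible terms, the contribution is therefore $-4\kappa\int\zeta_\delta\zeta_\delta'|s|^2$, and hence $-2\kappa|r(0)|^2$. We have shown that
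$$(I_1+I_2)'\ge2D-(a+2\kappa)|r(0)|^2+\int\mathcal P+\text{negligible terms}.\tag{5.8}$$

*Step 3: A cubic correction.* On $[0,4\delta]$, the function $z=u/q$ is uniformly close to $1$. It satisfies the Kirchhoff condition and
$$z_t=i(z_{xx}-2\beta z_x)-i(f-f_Q+\gamma)z-\mu'\frac{\partial_\mu Q}Qz .$$
Write $y=|z|$, and set
$$\Psi(z)=y\arg z-\operatorname{Im}z,\qquad I_3=\int(1-\zeta_\delta)\,\Xi Q\,\Psi(z).$$
The function $\Psi$ vanishes to third order at $z=1$, and its angular derivative is $y-\operatorname{Re}z$. Since $|x\beta'|\le\beta$, the weight in $I_3$ is Lipschitz uniformly in $\sigma$.

After one integration by parts, with no vertex term, the contribution of $z_{xx}-2\beta z_x$ to $I_3'$ is bounded by
$$C_\delta\int_0^{4\delta}\big(|z-1||z_x|^2+|z-1|^2|z_x|\big)=o(1)G .$$
The contributions of $\gamma$, of $\mu'$, and of $f-f_Q$ on $[\delta,4\delta]$ are also $o(1)G$. Thus
$$I_3'=-\int_0^\delta\Xi Q(f-f_Q)(y-\operatorname{Re}z)+o(1)G .$$
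Introduce
$$A(y)=\frac\sigma{\sigma+1}(y^{2\sigma+2}-1)-y^{2\sigma+1}+y,\qquad B(y)=y^{2\sigma+1}-1-(2\sigma+1)(y-1).$$
Substituting $r_1=Q(\operatorname{Re}z-1)$ in $\mathcal P$, we obtain
$$I_3'+\int_0^\delta\mathcal P=\int_0^\delta f_QQ^2\Big(\varphi'A+2\varphi\beta B+4\sigma\varphi\beta\,(y-\operatorname{Re}z)\Big)+o(1)G.\tag{5.9}$$

*Step 4: The layer at the vertex.* The function $A$ has the sign of $y-1$. For $y<1$, put $L=(1-y)(1-y^{2\sigma+1})$. Direct computations give
$$B+(\sigma+1)A=\sigma L,\qquad0\le A'\le1-y^{2\sigma+1},\qquad(A')^2\le(2\sigma+1)L .$$
In (5.9) we bound $A$ below by $\min(A,0)$ and integrate by parts, using $(f_QQ^2)'=-2(\sigma+1)\beta f_QQ^2$. The boundary term at $x=\delta$ is $o(1)G$, since $f_Q(\delta)$ is exponentially small. On $\{y<1\}$, the terms containing $A$ and $B$ become
$$2\sigma\varphi\beta f_QQ^2L-\varphi f_QQ^2A'y_x .$$
By (2.5), $xf_Q\le(1+\sigma^{-1})\beta$. So for small $\delta$ and large $\sigma$, Young's inequality gives
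$$\varphi f_QQ^2A'|y_x|\le\tfrac13\varphi'Q^2y_x^2+\tfrac53\sigma\varphi\beta f_QQ^2L .$$
Next, $L\ge6(1-y)^2$ for $y<1$ close to $1$ and $\sigma$ large, while $B\ge\sigma(y-1)^2$ for $y\ge1$. Since $(y-1)^2+2(y-\operatorname{Re}z)=|z-1|^2$, the right side of (5.9) is at least
$$\int_0^\delta2\sigma\varphi\beta f_Q|r|^2-\frac13\int_0^\delta\varphi'|r_x+\beta r|^2-o(1)G .$$
By (2.5), the weight $2\sigma\varphi\beta f_Q=-\varphi f_Q'$ concentrates at the vertex and has integral $a-\kappa+o(1)$. Hence
$$I_3'+\int_0^\delta\mathcal P\ge(a-\kappa)|r(0)|^2-\tfrac13D+\text{negligible terms}.\tag{5.10}$$

*Step 5: Conclusion.* Let $I=I_1+I_2+I_3$. By (5.3), (5.8) and (5.10),
$$I'\ge\tfrac53D-3\kappa|r(0)|^2+c_\delta\int\varphi'\Pi+\text{negligible terms}.$$
By (5.4) and (5.7), $3\kappa|r(0)|^2\le\frac32D$ up to negligible terms. We fix $\delta$ small, then $\varepsilon_0$ small and $\sigma_0$ large, and obtain $I'\ge cG$. Since $I=\int\varphi j+O(\|r\|_w)$, (3) follows. ∎

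## 6. Soliton resolution

From now on, $\delta$ is fixed and $\sigma\ge\sigma_0$.

### 6.1. Solutions which stay near the ground states

**Proposition 6.1.** *There exists $\ell_0\ge1$, and for every $K$ there exists $\varepsilon(K)>0$, both independent of $\sigma$, with the following property. Suppose that $M(u)\le M_0$ and that, for all $t\ge0$,*
$$\|u(t)\|_{H^1}\le K,\qquad d(u(t))\le\varepsilon(K),\qquad J_{\ell_0}(t)-J_{\ell_0}(0)\le3C_0/\ell_0 .$$
*Then $u$ resolves.*

*Proof.* *Step 1: Local decay.* We use case (I) of Proposition 5.1 if $|u(0,0)|\le\frac58$, and case (II) otherwise. Recall that $\lambda^2$ is Lipschitz in the mass. As long as the chosen case holds, (2) and (3) give
$$\int_0^tG+\big||u(t,0)|^2-|u(0,0)|^2\big|\le C\Big[\int\varphi j\Big]_0^t+C'\varepsilon(K).\tag{6.1}$$
The weight $\varphi-\delta^{-1}\zeta_{\ell_0}$ vanishes at the vertex and at infinity. Write $j=\operatorname{Im}(\bar ru_x)+\operatorname{Im}(\bar qr_x)$ and integrate the second term by parts. This shows that $\int\varphi j-\delta^{-1}J_{\ell_0}\to0$ as $\|r\|_w\to0$, uniformly in $\sigma$ for fixed $K$ and $\ell_0$.

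We may thus choose $\ell_0$, and then $\varepsilon(K)$, so that the right side of (6.1) is at most $\frac1{10}$. By continuity, the chosen case holds for all $t\ge0$, and $G\in L^1(0,\infty)$.

In the rest of the proof, constants may depend on $\sigma$ and $u$. By (1), $r$ is uniformly continuous in time for $\|\cdot\|_w$, so $\|r(t)\|_w\to0$. By (2), $M(q(t))$ converges, and hence so does $\kappa(t)$.

*Step 2: A space-time bound.* We rewrite (5.1) as
$$ir_t=Hr+|r|^{2\sigma}r+\mathcal F,\qquad|\mathcal F|+|\mathcal F_x|\lesssim e^{-\kappa_0x/2}\big(|r|+|r_x|+\sqrt G\big).$$
In particular, $e^{\kappa_0x/4}\mathcal F\in L^2((0,\infty);H^1)$.

Apply the computation (2.3) to $r$, with $\chi=\zeta$. The terms containing $\chi'$ or $\mathcal F$ are $O(G)$, and the differentiated quantity is bounded. Therefore $(\zeta|r|^2)_x\in L^2_{t,x}$. Since
$$\|r\|_\infty^6\lesssim\int\big((\zeta|r|^2)_x\big)^2+G,$$
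we obtain $r\in L^6_tL^\infty_x$. As $2\sigma\ge6$, it follows that $|r|^{2\sigma}r\in L^1((0,\infty);H^1)$.

*Step 3: Scattering.* The operator $H$ is the direct sum of a Robin Laplacian and $N-1$ Dirichlet Laplacians on the half-line. Their generalized eigenfunctions are
$$e_k=\frac{k\cos kx-a\sin kx}{\sqrt{k^2+a^2}}\qquad\text{and}\qquad e_k=\sin kx .$$
Both satisfy $|e_k(x)|^2\lesssim k(1+x)$. For any time interval $\mathcal I$, Minkowski's inequality in $x$ and Plancherel's theorem in $t$ give
$$\Big\|\int_{\mathcal I}\!\int_0^\infty e^{itk^2}e_k\,\mathcal F\,dx\,dt\Big\|_{L^2_k}\lesssim\int_0^\infty(1+x)^{1/2}\|\mathcal F(\cdot,x)\|_{L^2(\mathcal I)}\,dx .$$
For $k\ge1$, an additional factor $k$ is handled by one integration by parts in $x$. This replaces $\mathcal F$ by $\mathcal F_x$ and $\mathcal F(\cdot,0)$, with bounded coefficients.

Let $P_c$ be the projection onto the continuous subspace of $H$. We have shown that $\int_0^\infty e^{itH}P_c\mathcal F\,dt$ converges in $H^1$. By Duhamel's formula and Step 2, $e^{itH}P_cr(t)$ converges in $H^1$. Finally, $(1-P_c)r(t)\to0$ because $\|r(t)\|_w\to0$. ∎

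**Corollary 6.2.** *Let $v$ be nonradiating, with $\sup_t\|v(t)\|_{H^1}\le K$. If $d(v(t))\le\varepsilon(K)$ for all $t\ge0$, or for all $t\le0$, then $v(0)\in\mathcal B$.*

*Proof.* By time reversal we may assume the first alternative. By Proposition 6.1, $v$ resolves, with a ground state $Q_\kappa$ and a linear part $v_+$.

Suppose that $v_+\ne0$. The eigenfunction expansion and stationary phase give $0<c_1<c_2$ and $c>0$ such that $\int_{c_1t}^{c_2t}|v_x|^2\ge c$ for large $t$. Integrate over $t\in[t_0,2t_0]$. The region is covered by a bounded number of the sets in (3.1), so $ct_0\le C$. This is false for large $t_0$.

Hence $v_+=0$, and $v$ has the mass and energy of $Q_\kappa$. If $\kappa=a$, then $v=0$. Otherwise (2.6) gives $v(0)=e^{i\theta}Q_\kappa$. ∎

### 6.2. Arbitrary solutions

*Proof of Theorem 1.2.* Let $K_0$ be as in (4.1), and let $\sigma_1$ be given by Proposition 4.1 for $\varepsilon=\varepsilon(K_0)$. Fix $\sigma\ge\max(\sigma_0,\sigma_1)$. This condition depends only on $N$, $a$ and $M_0$. Let $u$ be a solution with $M(u)\le M_0$, and put $K=\sup_t\|u(t)\|_{H^1}$.

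*Step 1: Convergence along a sequence.* By Lemma 3.3, $u$ has a nonradiating limit solution $v$ with $E(v)\le0$. Proposition 4.1 and Corollary 6.2 give $v(0)\in\mathcal B$. Hence $\liminf_{t\to\infty}d(u(t))=0$.

*Step 2: Convergence for all times.* Suppose that $d(u(t))\not\to0$. Then there are $\varepsilon\in(0,\varepsilon(K)]$ and times $s_n<t_n$ tending to infinity such that
$$d(u(s_n))\to0,\qquad d(u(t))\le\varepsilon\ \text{ on }[s_n,t_n],\qquad d(u(t_n))=\varepsilon .$$
Any limit solution along $(s_n)$ is a standing wave with values in $\mathcal B$, so $t_n-s_n\to\infty$. A limit solution $v$ along $(t_n)$ is then nonradiating, and satisfies $d(v(t))\le\varepsilon$ for $t\le0$ and $d(v(0))=\varepsilon$. This contradicts Corollary 6.2.

Thus $d(u(t))\to0$. By Lemma 3.1, Proposition 6.1 applies to $u(t_0+\cdot)$ for large $t_0$, and $u$ resolves. ∎

*Proof of Corollary 1.3.* By Theorem 1.2, $e^{-itH}u_+$ is asymptotic to a compact subset of $H^1$. It converges weakly to zero and has constant mass, so $u_+=0$. We conclude by (2.6), as in Corollary 6.2. ∎
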